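\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\pom}{{\partial\Omega}}

\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}%
{\XXint\textstyle\scriptstyle{#1}}%
{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}%
\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$ }
\vcenter{\hbox{$#2#3$ }}\kern-.58\wd0}}
\def\avint{\Xint-}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Rectifiability of harmonic measure without singular integrals]
{Absolute continuity of harmonic measure implies rectifiability: a proof without singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

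\begin{abstract}
We give a short and elementary proof that the harmonic measure of an arbitrary domain in $\R^{n+1}$, $n\geq1$, is rectifiable on every set of finite $\HH^n$ measure on which it is absolutely continuous with respect to $\HH^n$. The Lipschitz graphs are produced directly, by a barrier and one integration by parts.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{HMMTV}, Hofmann, Martell, Mayboroda, Tolsa and Volberg proved that harmonic measure is rectifiable wherever it is absolutely continuous with respect to a set of finite $\HH^n$ measure. Their work removed a porosity hypothesis from a result of Azzam, Mourgoglou and Tolsa \cite{AMT}, and the two preprints were published together as \cite{AHM}. The proof depends on the solution of the David--Semmes problem in codimension one. The purpose of this paper is to prove the same theorem using only textbook facts about subharmonic functions and Hausdorff measure.

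The statement reads as follows.

\begin{theorem}\label{teo1}
Let $\Omega\subsetneq\R^{n+1}$, $n\geq1$, be open and connected, and denote by $\omega$ its harmonic measure with pole at a point $p\in\Omega$. If $E\subset\pom$ satisfies $\HH^n(E)<\infty$ and $\omega|_E\ll\HH^n|_E$, then there are countably many (rotated) $n$-dimensional Lipschitz graphs whose union contains $\omega$-almost every point of $E$.
\end{theorem}

Results in the opposite direction are much older. They start with the theorem of F. and M. Riesz \cite{RR} for planar domains bounded by a rectifiable curve, which was localized by Bishop and Jones \cite{BJ}. In higher dimensions, absolute continuity was obtained by Dahlberg \cite{Da} for Lipschitz domains, and by David and Jerison \cite{DJ} and Semmes \cite{Se} for NTA domains with Ahlfors regular boundary. All of these results assume some connectivity. Theorem \ref{teo1}, whose planar case was conjectured by Bishop \cite{Bi}, imposes no condition on the geometry of $\Omega$.

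The argument of \cite{HMMTV}, \cite{AHM} has three parts. First, Bourgain's estimate \cite{Bo} and a stopping time construction in the David--Mattila lattice \cite{DM} show that the maximal Riesz transform of $\omega$ is finite on a piece of $E$. Next, a non-homogeneous $Tb$ theorem of Nazarov, Treil and Volberg gives $L^2$ boundedness on a smaller piece. Finally, the theorem of Nazarov, Tolsa and Volberg \cite{NToV1}, \cite{NToV2} converts this into rectifiability. To our knowledge, every previous proof of the full theorem goes through Riesz transforms; see the notes \cite{PT} and the recent survey \cite{To}. For Ahlfors regular boundaries, and under the quantitative weak-$A_\infty$ hypothesis, singular integrals were avoided by Hofmann, Le, Martell and Nystr\"om \cite{HLMN}, who built on work of Lewis and Vogel \cite{LV}.

None of these results is used below. We deduce Theorem \ref{teo1} from a statement that involves no domain. For a non-negative function $u$ on an open set $U\subset\R^{n+1}$, consider the set of zeros at which $u$ grows exactly linearly,
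$$
S(u)=\Bigl\{x\in U:\ 0<\limsup_{r\to0}\,\frac1r\sup_{B(x,r)}u<\infty\Bigr\}.
$$

\begin{theorem}\label{teo2}
If $u\geq0$ is subharmonic in an open set $U\subset\R^{n+1}$, $n\geq1$, then $\HH^n$-almost all of $S(u)$ is covered by countably many Lipschitz graphs.
\end{theorem}

Theorem \ref{teo1} follows because, by Jensen's formula, $\omega$-almost every point of $E$ belongs to $S(u)$ when $u$ is the Green function. Working with all subharmonic functions lets us replace $u$ by a Lipschitz function $v$, through a sup-convolution. The main step is then Lemma \ref{lemkey}, a version of Hopf's lemma in measure: if $v(0)=0$ and $v(e)\geq\theta$ for a unit vector $e$, then $\Delta v$ gives a definite mass to the points from which $v$ increases at a definite rate in the direction $e$. The zeros of $v$ with this property lie on Lipschitz graphs, and the density theorem for Hausdorff measure finishes the proof. The plane needs no separate treatment, and Wiener regularity plays no role.

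The ingredients of the key lemma are classical, although we have not seen them combined in this way. We compare $v$ with a barrier of Hopf type. As in the Alexandrov--Bakelman--Pucci method \cite{CC}, we estimate from below the set where a function touches an envelope; our envelope is the monotone one from F. Riesz's rising sun lemma. The estimate itself is a finite difference form of the Rellich identity, which Jerison and Kenig \cite{JK} applied to harmonic measure. Sup-convolution is a standard device in the theory of viscosity solutions \cite{CC}. Contact sets of a different kind, for radial envelopes of subharmonic functions, were recently used by Badger and Jain \cite{BaJ} to bound the dimension of harmonic measure. The facts about the Green function in Section \ref{secend} are known, and their sources are indicated there.

\section{Preliminaries}

Balls are open, $m$ is Lebesgue measure in $\R^{n+1}$, and $\chi_A$ is the characteristic function of $A$. As in \cite{Ma}, measures are regarded as Borel regular outer measures, so the set $E$ in Theorem \ref{teo1} need not be measurable. A Lipschitz graph is a set $\{z+\varphi(z)\,e:z\in e^\perp\}$, where $e$ is a unit vector and $\varphi:e^\perp\to\R$ is Lipschitz.

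The upper density of a Radon measure $\nu$ is
$$
\Theta^*(\nu,x)=\limsup_{r\to0}\frac{\nu(B(x,r))}{r^n}.
$$
The only result that we need from geometric measure theory is the usual density theorem.

\begin{lemma}[{\cite[Theorem 6.9]{Ma}}]\label{lemdens}
Let $\nu$ be a Radon measure in $\R^{n+1}$, $A\subset\R^{n+1}$ and $0<\lambda<\infty$. If $\Theta^*(\nu,\cdot)\geq\lambda$ on $A$, then $\lambda\,\HH^n(A)\leq C\,\nu(A)$. If $\Theta^*(\nu,\cdot)\leq\lambda$ on $A$, then $\nu(A)\leq C\lambda\,\HH^n(A)$. The constant $C$ depends only on $n$.
\end{lemma}

It has three immediate consequences. They are local, so they also hold for Radon measures on an open set.
\begin{itemize}
\item[(a)] $\Theta^*(\nu,x)<\infty$ for $\HH^n$-a.e.\ $x$.
\item[(b)] If $\nu(A)=0$, then $\Theta^*(\nu,x)=0$ for $\HH^n$-a.e.\ $x\in A$.
\item[(c)] If $\HH^n(A)<\infty$, then $\Theta^*(\nu,x)>0$ for $\nu$-a.e.\ $x\in A$.
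\end{itemize}

If $u$ is subharmonic in $U$, its distributional Laplacian $\mu=\Delta u$ is a non-negative Radon measure on $U$, called the Riesz measure of $u$. Jensen's formula (see \cite[Chapter 3]{HK}) states that, whenever $\overline{B(x,r)}\subset U$,
\begin{equation}\label{eqjensen}
\avint_{\partial B(x,r)}u\,d\HH^n=u(x)+c_n\int_0^r\frac{\mu(B(x,t))}{t^n}\,dt,
\end{equation}
where $c_n>0$ depends only on $n$. If $u$ is also Lipschitz, then
\begin{equation}\label{eqparts}
\int g\,d\mu=-\int\nabla g\cdot\nabla u\,dm
\end{equation}
for every Lipschitz function $g$ with compact support in $U$, as one sees by mollifying $g$.

\section{Proof of Theorem \ref{teo2} for Lipschitz functions}

This section is devoted to the following special case, which contains the whole difficulty.

\begin{propo}\label{proplip}
Let $v:\R^{n+1}\to\R$ be $1$-Lipschitz, and suppose that $v$ is non-negative and subharmonic in an open set $U$. Then $\HH^n$-almost all of $S(v|_U)$ is covered by countably many Lipschitz graphs.
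\end{propo}

\subsection{The cone points}

Let $Z=\{x\in U:v(x)=0\}$, and fix a countable dense subset $\Sigma$ of the unit sphere. For $e\in\Sigma$ and an integer $j\geq1$, set
$$
\Gamma_{e,j}=\bigl\{x\in Z:\ v(x+te)\geq t/j\ \text{ for all }0\leq t\leq1/j\bigr\}.
$$
These sets are relatively closed in $U$, so their union $\Gamma$ is a Borel set.

\begin{lemma}\label{lemcone}
The set $\Gamma$ is contained in a countable union of Lipschitz graphs.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $e^\perp$. Take $x,y\in\Gamma_{e,j}$ with $|x-y|\leq1/j$, labelled so that $t=(y-x)\cdot e\geq0$. Since $v(y)=0$,
$$
t/j\leq v(x+te)-v(y)\leq|x+te-y|=|\Pi(x)-\Pi(y)|.
$$
Hence every subset of $\Gamma_{e,j}$ of diameter at most $1/j$ is the graph of a $j$-Lipschitz function on a subset of $e^\perp$. Such a function has a Lipschitz extension to $e^\perp$, and $\Gamma$ is a countable union of such subsets.
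\end{proof}

\subsection{The key lemma}

\begin{lemma}[Key lemma]\label{lemkey}
For each $0<\theta\leq1$ there is $c=c(n,\theta)>0$ with the following property. Let $v:\R^{n+1}\to\R$ be $1$-Lipschitz, and suppose that in $B(0,2)$ it is non-negative and subharmonic, with Riesz measure $\mu$. Assume that $v(0)=0$ and that $v(e)\geq\theta$ for some unit vector $e$. Then there is a compact set $K\subset B(0,2)$ such that $\mu(K)\geq c$ and
\begin{equation}\label{eqkey}
v(y+te)\geq v(y)+c\,t\qquad\text{for all $y\in K$ and $0\leq t\leq c$.}
\end{equation}
\end{lemma}

\begin{proof}
After a rotation, $e=e_{n+1}$. We write $y=(y',y_{n+1})$. All constants in the proof depend only on $n$ and $\theta$.

\medskip
\noindent\emph{Step 1: the barrier.}
Put $\beta=32/\theta^2$, $\lambda=2n\beta+1$ and $a=\frac\theta2\exp(-2\lambda)$, and define
\begin{gather*}
\psi(y)=1+y_{n+1}-\beta|y'|^2,\qquad P=a\bigl(\exp(\lambda\psi)-1\bigr),\\
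D=\{y:\ \psi(y)\geq0,\ y_{n+1}\leq1\}.
\end{gather*}
On $D$ we have $0\leq\psi\leq2$, $|y'|\leq\theta/4$ and $|y_{n+1}|\leq1$. Thus $D$ is a compact convex subset of $B(0,2)$. Moreover, on $D$,
\begin{equation}\label{eqbar}
P<\theta/2,\qquad\partial_{n+1}P\geq a,\qquad\Delta P\geq a.
\end{equation}
The last bound holds because $\Delta P=a\lambda\exp(\lambda\psi)\,(\lambda|\nabla\psi|^2-2n\beta)$ and $|\nabla\psi|\geq1$.

If $y\in D$ and $y_{n+1}\geq1-\theta/4$, then $|y-e|\leq\theta/2$, and so $v(y)\geq\theta/2>P(y)$. If $y\in D$ and $\psi(y)=0$, then $v(y)\geq0=P(y)$. In particular $P\leq v$ on $\partial D$. Therefore
$$
f=\chi_D\,\max(P-v,0)
$$
is Lipschitz in $\R^{n+1}$ with constant $\Lambda=1+\max_D|\nabla P|$, and
\begin{equation}\label{eqsupp}
\{f>0\}\subset D\cap\{y_{n+1}<1-\theta/4\}.
\end{equation}
Since $f(0)=P(0)\geq a$, we have $f\geq a/2$ on $B(0,a/(2\Lambda))$. So there are $c_1,h_0>0$ such that
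\begin{equation}\label{eqmass}
\int_{\{0<y_{n+1}<h\}}f\,dm\geq c_1h\qquad\text{for }0<h\leq h_0.
\end{equation}

\medskip
\noindent\emph{Step 2: the monotone envelope.}
Fix $0<h\leq h_0$ and let
$$
F(y)=\max_{k=0,1,2,\dots}f(y+khe),\qquad F_h(y)=F(y+he),\qquad g=F-F_h.
$$
The function $F$ is non-negative and $\Lambda$-Lipschitz, and it vanishes outside the half-cylinder $T=\{|y'|\leq1,\ y_{n+1}\leq1\}$. Since $F=\max(f,F_h)$, we have $0\leq g\leq\Lambda h$. On the open set $V=\{g>0\}$ we have $F=f>F_h\geq0$. Consequently,
\begin{equation}\label{eqcontact}
V\subset\{f>0\}\subset D\qquad\text{and}\qquad F=P-v\ \text{ on }V.
\end{equation}

If $\Phi$ is bounded, measurable and zero outside $T$, a change of variables gives
\begin{equation}\label{eqtele}
\int_{\{y_{n+1}>s\}}\bigl(\Phi(y)-\Phi(y+he)\bigr)\,dm(y)=\int_{\{s<y_{n+1}<s+h\}}\Phi\,dm
\end{equation}
for every $s\in\R$. Take $\Phi=F$ and $s=0$. Since $g\geq0$ and $F\geq f$, \eqref{eqmass} yields
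\begin{equation}\label{eqg}
\int g\,dm\geq c_1h.
\end{equation}

\medskip
\noindent\emph{Step 3: integration by parts.}
The gradient of a Lipschitz function vanishes a.e.\ on its zero set, so $\nabla g=0$ a.e.\ outside $V$. Together with \eqref{eqcontact}, this shows that a.e.\ in $\R^{n+1}$,
$$
\nabla g\cdot\nabla(P-v)=\nabla g\cdot\nabla F=(\nabla F-\nabla F_h)\cdot\nabla F
\geq\tfrac12\bigl(|\nabla F|^2-|\nabla F_h|^2\bigr).
$$
We integrate this over the half-space $\{y_{n+1}>-1\}$, which contains $V$, and use \eqref{eqtele} with $\Phi=|\nabla F|^2$. This gives
$$
\int\nabla g\cdot\nabla(P-v)\,dm\geq\frac12\int_{\{-1<y_{n+1}<-1+h\}}|\nabla F|^2\,dm\geq0.
$$
As $g$ is Lipschitz and supported in $D$, by \eqref{eqparts} the left side equals $\int g\,d\mu-\int g\,\Delta P\,dm$. Hence, by \eqref{eqbar} and \eqref{eqg},
$$
\Lambda h\,\mu(V)\geq\int g\,d\mu\geq\int g\,\Delta P\,dm\geq a\,c_1h.
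$$
Thus $\mu(V)\geq c_2:=a\,c_1/\Lambda$, and this bound does not depend on $h$.

\medskip
\noindent\emph{Step 4: the set $K$.}
Let $K_h$ be the compact set of those $y\in D$ such that
\begin{equation}\label{eqKh}
v(y+te)\geq v(y)+a\,t
\end{equation}
for every $t\in\{h,2h,3h,\dots\}$ with $t\leq\theta/4$. We claim that $V\subset K_h$. Indeed, let $y\in V$ and let $t$ be as above. By \eqref{eqsupp}, the segment from $y$ to $y+te$ lies in $D$. Also,
$$
(P-v)(y)=F(y)>F_h(y)\geq f(y+te)\geq(P-v)(y+te).
$$
So $v(y+te)-v(y)\geq P(y+te)-P(y)\geq a\,t$ by \eqref{eqbar}, as claimed. Therefore $\mu(K_h)\geq c_2$.

The sets $K_h$ with $h=2^{-i}h_0$ decrease as $i\to\infty$, and $\mu(D)<\infty$. So their intersection $K$ satisfies $\mu(K)\geq c_2$. For $y\in K$, the inequality \eqref{eqKh} holds for a dense set of $t\in[0,\theta/4]$, and hence for all such $t$. The lemma follows with $c=\min(a,c_2,\theta/4)$.
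\end{proof}

\subsection{End of the proof of Proposition \ref{proplip}}

Let $\mu$ be the Riesz measure of $v$ in $U$, and let $\nu$ be its restriction to $(U\setminus Z)\cup\Gamma$. We will show that
\begin{equation}\label{eqclaim}
\Theta^*(\nu,x)>0\qquad\text{for every }x\in S(v|_U).
\end{equation}
This is enough. Indeed, $S(v|_U)\subset Z$ and $\nu(Z\setminus\Gamma)=0$, so \eqref{eqclaim} and (b) give $\HH^n(S(v|_U)\setminus\Gamma)=0$. Lemma \ref{lemcone} then provides the graphs.

Fix $x\in S(v|_U)$. There are $0<\theta\leq1$, radii $r_k\to0$ and unit vectors $\xi_k$ such that $B(x,2r_k)\subset U$ and $v(x+r_k\xi_k)>\theta r_k$. By continuity, we can take $\xi_k\in\Sigma$. The function $y\mapsto v(x+r_ky)/r_k$ satisfies the hypotheses of the key lemma with $e=\xi_k$, and its Riesz measure is $A\mapsto r_k^{-n}\mu(x+r_kA)$. Scaling back, we get a compact set $K^k\subset B(x,2r_k)$ with $\mu(K^k)\geq c\,r_k^n$ such that
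$$
v(y+t\xi_k)\geq v(y)+c\,t\qquad\text{for all $y\in K^k$ and $0\leq t\leq c\,r_k$.}
$$
In particular, $K^k\cap Z\subset\Gamma_{\xi_k,j}$ as soon as $1/j\leq\min(c,c\,r_k)$. Thus $K^k\subset(U\setminus Z)\cup\Gamma$, and so
$$
\nu(B(x,2r_k))\geq\mu(K^k)\geq c\,r_k^n.
$$
Since $c$ does not depend on $k$, this proves \eqref{eqclaim}.\qed

\section{Proof of Theorem \ref{teo2} for a general subharmonic function}

The set $U$ is a countable union of balls $B$ with $\overline{2B}\subset U$, so it suffices to cover $S(u)\cap B$ for one such ball. Let $\rho$ be its radius. By upper semicontinuity, $M=\sup_{2B}u$ is finite. For each integer $L>M/\rho$, define
$$
v_L(y)=\sup_{z\in2B}\bigl(u(z)-L|y-z|\bigr),\qquad y\in\R^{n+1}.
$$
This function is $L$-Lipschitz, and $v_L\geq u\geq0$ in $B$. The terms with $|y-z|\geq\rho$ are negative, so
$$
v_L(y)=\sup_{|\xi|<\rho}\bigl(u(y+\xi)-L|\xi|\bigr)\qquad\text{for }y\in B.
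$$
Thus, in $B$, the continuous function $v_L$ is a supremum of subharmonic functions. It inherits the sub-mean value inequality from them, and is therefore subharmonic in $B$. Applying Proposition \ref{proplip} to $v_L/L$, we find that $\HH^n$-almost all of $S(v_L|_B)$ is covered by countably many Lipschitz graphs.

Now let $x\in S(u)\cap B$. Since $u$ is bounded in $2B$ and grows at most linearly at $x$, for large $L$ we have $u(z)\leq L|z-x|$ for all $z\in2B$. For such $L$ we get $v_L(x)=0$. Hence, for small $r$,
$$
\sup_{B(x,r)}u\leq\sup_{B(x,r)}v_L\leq Lr,
$$
which shows that $x\in S(v_L|_B)$. So $S(u)\cap B\subset\bigcup_LS(v_L|_B)$, and the theorem follows.\qed

\section{Proof of Theorem \ref{teo1}}\label{secend}

\subsection{The Green function of a bounded domain}

Suppose first that $\Omega$ is bounded. Then $\omega$ is the probability measure on $\pom$ for which $\int\varphi\,d\omega$ is the value at $p$ of the Perron solution with data $\varphi\in C(\pom)$. If $w\in C(\overline\Omega)$ is superharmonic in $\Omega$, it is an upper function for its own boundary values, and so
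\begin{equation}\label{eqperron}
\int w\,d\omega\leq w(p).
\end{equation}
If $w$ is harmonic in $\Omega$, we can apply this to $-w$ as well, so equality holds.

Let $\EE$ be the fundamental solution of $-\Delta$. It is a positive multiple of $|x|^{1-n}$ if $n\geq2$, and of $-\log|x|$ if $n=1$. Set
$$
u(x)=\EE(x-p)-\int\EE(x-z)\,d\omega(z),\qquad x\in U:=\R^{n+1}\setminus\{p\}.
$$
This function is subharmonic in $U$, with Riesz measure $\omega$. The truncations $\EE_j=\min(\EE,j)$ are continuous and superharmonic in $\R^{n+1}$. Applying \eqref{eqperron} to $w=\EE_j(x-\cdot)$ and letting $j\to\infty$, we see that $u\geq0$.

The use of Fubini's theorem in the next proof is taken from \cite[Section 3.2]{AHM}; it appears in the present form in \cite[Proposition 2.1]{BaJ}.

\begin{lemma}\label{lemgreen}
The set $S(u)$ contains $\omega$-almost every point $x\in\pom$ such that $0<\Theta^*(\omega,x)<\infty$.
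\end{lemma}

\begin{proof}
Since $\omega$ is finite, each $x\in\pom$ with $\Theta^*(\omega,x)<\infty$ belongs to one of the compact sets
$$
A_k=\{x\in\pom:\ \omega(B(x,r))\leq k\,r^n\ \text{ for all }r>0\},\qquad k=1,2,\dots
$$
Fix $k$ and put $\sigma=\omega|_{A_k}$. Then $\sigma(B(x,r))\leq k(2r)^n$ for all $x\in\R^{n+1}$ and $r>0$. Summing over dyadic annuli, we find that $\int_{B(x,\delta)}|\EE(x-z)|\,d\sigma(z)\to0$ as $\delta\to0$, uniformly in $x$. So $w=\EE*\sigma$ is the uniform limit of the continuous functions $\EE_j*\sigma$. Thus $w$ is continuous in $\R^{n+1}$, and it is harmonic in $\Omega$. Since $\EE$ is even and bounded below on bounded sets, Fubini's theorem and the case of equality in \eqref{eqperron} give
$$
\int u\,d\sigma=w(p)-\int w\,d\omega=0.
$$
Therefore $u=0$ at $\omega$-almost every point of $A_k$.

Let $x\in A_k$ satisfy $u(x)=0$ and $\Theta^*(\omega,x)>0$, and let $0<r<|x-p|/3$. By \eqref{eqjensen}, the mean of $u$ over $\partial B(x,s)$ is at most $c_nks$ for $0<s\leq2r$. As $u\geq0$ is subharmonic, for every $y\in B(x,r)$ we get
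$$
u(y)\leq\avint_{B(y,r)}u\,dm\leq2^{n+1}\avint_{B(x,2r)}u\,dm\leq2^{n+2}c_nk\,r.
$$
In the other direction, \eqref{eqjensen} gives
$$
\sup_{B(x,3r)}u\geq c_n\int_r^{2r}\frac{\omega(B(x,t))}{t^n}\,dt\geq2^{-n}c_n\,r\,\frac{\omega(B(x,r))}{r^n}.
$$
These two estimates show that $x\in S(u)$.
\end{proof}

\subsection{End of the proof for bounded domains}

By (a) and the absolute continuity of $\omega|_E$, we have $\Theta^*(\omega,x)<\infty$ for $\omega$-a.e.\ $x\in E$. By (c) and the assumption $\HH^n(E)<\infty$, we have $\Theta^*(\omega,x)>0$ for $\omega$-a.e.\ $x\in E$. So $\omega(E\setminus S(u))=0$ by Lemma \ref{lemgreen}. Theorem \ref{teo2} provides a countable union $G$ of Lipschitz graphs with $\HH^n(S(u)\setminus G)=0$. Using absolute continuity once more, we conclude that $\omega(E\setminus G)=0$.

\subsection{Unbounded domains}

We argue by exhaustion, as in \cite[Section 4.2]{AHM}. For $R=1,2,\dots$, let $B_R=B(p,R)$, let $\Omega_R$ be the component of $\Omega\cap B_R$ that contains $p$, and let $\omega_R$ be the harmonic measure of $\Omega_R$ with pole at $p$. For every Borel set $A\subset\pom$,
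\begin{equation}\label{eqexh}
\omega_R(A\cap B_R)\nearrow\omega(A)\qquad\text{as }R\to\infty.
\end{equation}
This is the usual construction of harmonic measure in an unbounded domain. (In probabilistic terms, the left side is the probability that Brownian motion started at $p$ exits $\Omega$ through $A$ before it leaves $B_R$.)

By \eqref{eqexh}, the hypotheses of Theorem \ref{teo1} hold for the bounded domain $\Omega_R$ and the set $E\cap B_R\cap\partial\Omega_R$. Let $G$ be the union of the Lipschitz graphs obtained in this way for all $R$. For each $R$ there is a Borel set $N_R$ with $E\setminus G\subset N_R\subset\pom$ and $\omega_R(N_R\cap B_R)=0$. Applying \eqref{eqexh} to $A=\bigcap_RN_R$, we obtain $\omega(E\setminus G)=0$. This completes the proof of Theorem \ref{teo1}.\qed

\end{document}
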